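# The optimal constant in the Bárány–Gromov selection theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every continuous map from the $(n-1)$-simplex to $\mathbb R^d$, some point lies in the images of at least $\frac{(d+1)!}{(d+1)^{d+1}}\binom n{d+1}$ of the $d$-faces. The constant is optimal in every dimension, even for affine maps. This proves the conjecture of Bukh, Matoušek and Nivasch on the first selection lemma and shows that the affine and topological selection constants coincide. We also extend the Matoušek–Wagner estimate for the cofilling profile of the simplex from dimensions $2$ and $3$ to all dimensions.

## 1. Introduction

For a finite set $V$, let $\Delta_V$ be the simplex of probability vectors on $V$. For $S\subseteq V$, we regard $\Delta_S$ as a closed face of $\Delta_V$. All homology and cohomology has coefficients in $\mathbb F_2$.

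Let $c_d$ be the supremum of the numbers $c$ such that, for any $n$ points in general position in $\mathbb R^d$, some point of $\mathbb R^d$ lies in at least $c\binom n{d+1}-O(n^d)$ of the $d$-simplices they span. Define $c_d^{\rm top}$ in the same way, using the images of the $d$-faces under an arbitrary continuous map $\Delta_V\to\mathbb R^d$ with $|V|=n$. Clearly $c_d^{\rm top}\le c_d$. Put
$$
\gamma_d=\frac{(d+1)!}{(d+1)^{d+1}}\sim\sqrt{2\pi d}\,e^{-d-1}.
$$

### Previous results

Boros and Füredi [BF] proved $c_2\ge 2/9$. Bárány [B] proved $c_d\ge(d+1)^{-d}$, and Wagner [W] improved this to $(d^2+1)/(d+1)^{d+1}$. Gromov [G] proved
$$
c_d^{\rm top}\ge\frac{2d}{(d+1)!\,(d+1)} .
$$
See Karasev [K] and Jiang [J] for simpler proofs in the affine case.

Matoušek and Wagner [MW] improved Gromov's bound slightly for large $d$. For $d=3$ they raised it from $0.0625$ to $0.06332$. Král', Mach and Sereni [KMS] obtained further improvements, including $c_3\ge0.07480$. To my knowledge these are the best previous lower bounds. As $d\to\infty$, all of them have the form $e^{-(1+o(1))d\log d}$.

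In the other direction, Bukh, Matoušek and Nivasch [BMN, Theorem 1.3] constructed, for every $d\ge2$, sets of $n$ points in $\mathbb R^d$ for which no point lies in more than $(n/(d+1))^{d+1}+O(n^d)$ spanned $d$-simplices. The case $d=1$ is trivial. Thus
$$
c_d\le\gamma_d. \tag{1}
$$
They conjectured that equality holds; see also [BK, Conjecture 7.5]. Equality was known only for $d\le2$.

### New results

**Theorem 1.** *Let $d\ge1$, and let $M$ be $\mathbb R^d$ or any other triangulable $d$-manifold without boundary. Let $T\colon\Delta_V\to M$ be continuous, and let $v_0,\dots,v_d$ be independent samples from a probability distribution $\mu$ on $V$. Then there is a point $x\in M$ such that*
$$
\Pr\big[x\in T(\Delta_{\{v_0,\dots,v_d\}})\big]\ge\gamma_d .
$$

**Corollary 2.**

*(a) If $|V|=n\ge d+1$, then some point of $M$ lies in the images of at least $\gamma_d\binom n{d+1}$ of the $d$-faces of $\Delta_V$.*

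*(b) For every $d\ge1$,*
$$
c_d=c_d^{\rm top}=\frac{(d+1)!}{(d+1)^{d+1}}.
$$
*In particular, $c_3=3/32=0.09375$.*

*(c) For every Borel probability measure on $\mathbb R^d$, some point lies in the convex hull of $d+1$ independent samples with probability at least $\gamma_d$.*

Gromov's method bounds $c_d^{\rm top}$ in terms of the *cofilling profiles* $\varphi_1,\dots,\varphi_d$, whose definition we recall in Section 5. Matoušek and Wagner showed that this estimate cannot reach $\gamma_d$ when $d=3$ or $d$ is large. Our proof of Theorem 1 does not use these profiles, but we also obtain a result about them.

Matoušek and Wagner proved $\varphi_d(\alpha)\ge\frac{d+1}d\alpha-O(\alpha^2)$ for $d=2,3$ [MW, Theorems 5 and 6], and [KMS] sharpened the bound for $d=2$. It was suggested in [MW] that $\varphi_d(\alpha)\ge\frac{d+1}d\alpha-o(\alpha)$ should hold for all $d$. We prove this with an error term of the optimal order.

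**Theorem 3.** *For every $d\ge1$ there is a constant $C_d$ such that*
$$
\varphi_d(\alpha)\ge\tfrac{d+1}d\,\alpha-C_d\,\alpha^2\qquad\text{for all }\alpha\ge0 .
$$

For small $\alpha$, [MW, Proposition 7] gives $\varphi_d(\alpha)\le\frac{d+1}d\alpha(1-\alpha)$. Hence $\varphi_d(\alpha)=\frac{d+1}d\alpha-\Theta(\alpha^2)$ as $\alpha\to0$. We do not determine $\varphi_d$ exactly.

### The method

Throughout, $k=d+1\ge2$. Following Gromov, we encode the faces covering a point by a mod 2 cocycle, which is a $k$-uniform hypergraph. The new step is to let the vertex weights vary and to apply Morse theory to the weighted number of edges. This function is the Lagrangian polynomial of the hypergraph, which goes back to Motzkin and Straus [MS].

A trace computation shows that every critical point with positive value has index at least $d$. Index exactly $d$ occurs only for a balanced complete $k$-partite hypergraph, where the value is $k^{-k}$. Consequently, a $d$-parameter family that stays below this value is homologically trivial.

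The index bound is modelled on Simons's theorem [Si] that a closed minimal submanifold of a round sphere has index at least its codimension, with equality only for great spheres. Passing from an index bound to the vanishing of homology follows the Morse-theoretic proof of the Lefschetz theorem [M, §7].

Besides elementary algebraic topology and Sard's theorem, we use three standard facts.

* **(T1)** If a smooth function on a closed manifold has only nondegenerate critical points between two regular values, then the larger sublevel set is obtained from the smaller, up to homotopy, by attaching one $j$-cell for each such critical point of index $j$ [M, §3].
* **(T2)** Finitely many compact semialgebraic subsets of a Euclidean space can be triangulated simultaneously [BCR, §9.2].
* **(T3)** For every $d$-manifold $M$ without boundary there is a class $u\in H^d(M\times M,\,M\times M\setminus\mathrm{diag})$ whose restriction to $\{p\}\times(M,M\setminus\{p\})$ is the generator for every $p\in M$ [Sp, §6.2]. For $M=\mathbb R^d$, it is the pullback of the generator of $H^d(\mathbb R^d,\mathbb R^d\setminus\{0\})$ under $(p,b)\mapsto b-p$.

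## 2. The index of a critical point

We identify a mod 2 simplicial cochain with its support. Thus a $d$-cocycle on the simplex $\Delta_W$ is a family $F\subseteq\binom Wk$ such that every $(k+1)$-subset of $W$ contains an even number of members of $F$. We call the members of $F$ *edges*. A cocycle has the following exchange property.

> **(E)** If $\sigma\in F$ and $c\in W\setminus\sigma$, then $(\sigma\setminus\{v\})\cup\{c\}\in F$ for some $v\in\sigma$.

Define
$$
P_F(w)=\sum_{\sigma\in F}\ \prod_{i\in\sigma}w_i .
$$
For $w\in\Delta_W$, the number $k!\,P_F(w)$ is the probability that $k$ independent samples from $w$ are distinct and form an edge.

The *index* of a critical point, degenerate or not, is the largest dimension of a subspace on which the Hessian is negative definite.

**Lemma 4.** *Let $F\subseteq\binom Wk$ satisfy (E). Let $w$ be a critical point of $P_F|_{\Delta_W}$ in the relative interior of $\Delta_W$, with $P_F(w)>0$. If its index is at most $k-1$, then $P_F(w)=k^{-k}$.*

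*Proof.* Write $P=P_F$. Choose a random edge $\boldsymbol\sigma$ according to
$$
\Pr[\boldsymbol\sigma=\sigma]=\frac{\prod_{i\in\sigma}w_i}{P(w)} .
$$
Every edge has positive probability. Since $w$ is critical, all the partial derivatives $\partial_iP(w)$ are equal. By Euler's identity their common value is $kP(w)$. Hence
$$
\Pr[i\in\boldsymbol\sigma]=\frac{w_i\,\partial_iP(w)}{P(w)}=kw_i. \tag{2}
$$

*The Hessian.* Give $\mathbb R^W$ the inner product $\langle g,h\rangle=k\sum_iw_ig_ih_i$, and write $h(\sigma)=\sum_{i\in\sigma}h_i$. Define a self-adjoint positive semidefinite operator $A$ by
$$
\langle Ag,h\rangle=\mathbb E\big[g(\boldsymbol\sigma)h(\boldsymbol\sigma)\big].
$$
The tangent vectors to $\Delta_W$ at $w$ are the vectors $(w_ih_i)_i$ with $h\in\mathbf 1^\perp$. By (2),
$$
\frac1{P(w)}\,\frac{d^2}{d\varepsilon^2}\Big|_{\varepsilon=0}P\big((w_i+\varepsilon w_ih_i)_i\big)
=\mathbb E\Big[h(\boldsymbol\sigma)^2-\sum_{i\in\boldsymbol\sigma}h_i^2\Big]
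=\langle(A-I)h,h\rangle .
$$
Also by (2), $\langle A\mathbf 1,h\rangle=k\,\mathbb E[h(\boldsymbol\sigma)]=k\langle\mathbf 1,h\rangle$ for all $h$. So $A\mathbf 1=k\mathbf 1$, and $\mathbf 1^\perp$ is invariant under $A$. The index is therefore the number of negative eigenvalues of $A-I$ on $\mathbf 1^\perp$.

*The trace.* In the orthonormal basis $e_i/\sqrt{kw_i}$, the diagonal entries of $A$ are $\Pr[i\in\boldsymbol\sigma]/(kw_i)=1$. Thus $\operatorname{tr}(A-I)=0$. Removing the eigenvalue $k-1$ belonging to $\mathbf 1$ gives
$$
\operatorname{tr}\big((A-I)|_{\mathbf 1^\perp}\big)=-(k-1).
$$
Every eigenvalue of $A-I$ is at least $-1$, and by assumption at most $k-1$ of them are negative. Hence exactly $k-1$ of them equal $-1$. That is,
$$
\dim\ker A=k-1 .
$$

*The structure of $F$.* Choose a basis $h^1,\dots,h^{k-1}$ of $\ker A$, and put $q_i=(h^1_i,\dots,h^{k-1}_i)$ for $i\in W$. The vectors $q_i$ span $\mathbb R^{k-1}$. Every $h\in\ker A$ satisfies $\mathbb E[h(\boldsymbol\sigma)^2]=0$, so
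$$
\sum_{i\in\sigma}q_i=0\qquad\text{for every }\sigma\in F. \tag{3}
$$
Applying (3) to both edges in (E) shows that the exchanged vertices satisfy $q_v=q_c$.

Fix any edge $\sigma$. We have just shown that every value of $q$ on $W$ already occurs on $\sigma$. So the $k$ vectors $q_i$, $i\in\sigma$, span $\mathbb R^{k-1}$, and (3) is their only linear dependence up to scaling. In particular they are distinct.

It follows that $q$ takes exactly $k$ values. Its level sets $W_1,\dots,W_k$ partition $W$, and every edge has exactly one vertex in each class. Since exchanged vertices lie in the same class, (E) says that replacing a vertex of an edge by any other vertex of its class gives an edge. Thus $F$ consists of all transversals of $W_1,\dots,W_k$.

Finally, summing (2) over $i\in W_j$ gives $1=k\sum_{i\in W_j}w_i$. Therefore
$$
P(w)=\prod_{j=1}^k\sum_{i\in W_j}w_i=k^{-k}. \qquad\square
$$

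## 3. The homology of sublevel sets

Let $X$ be a finite simplicial complex, realized as a union of faces of $\Delta_W$. Let $F$ be a $d$-cocycle on $X$, and define $P_F$ by the same formula as before. For $t\ge0$ put
$$
X_t=\{w\in X:P_F(w)\le t\}.
$$
Note that $X_0$ is the subcomplex formed by the faces that contain no member of $F$.

**Proposition 5.** *For almost every $t\in(0,k^{-k})$, we have $H_j(X_t,X_0)=0$ for all $j\le d$.*

*Proof.* In Steps 1–3 we assume that $X=\Delta_W$ is a simplex. We may also assume $F\neq\emptyset$, since otherwise $X_t=X_0$.

**Step 1: passing to a sphere.** Let $\Sigma$ be the unit sphere in $\mathbb R^W$. Define the smooth function
$$
f\colon\Sigma\to\mathbb R,\qquad f(z)=P_F\big((z_i^2)_{i\in W}\big).
$$
We claim that every critical point $z$ with $0<f(z)<k^{-k}$ has index at least $k$.

Let $S=\{i:z_i\ne0\}$. Then $z$ is also a critical point of the restriction of $f$ to $\Sigma\cap\mathbb R^S$. Near $z$, squaring the coordinates is a diffeomorphism from this subsphere onto an open subset of the relative interior of $\Delta_S$. The family $F\cap\binom Sk$ is a cocycle on $\Delta_S$, so it satisfies (E). By Lemma 4, the restriction of $f$ has index at least $k$ at $z$.

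At a critical point of $f$, the Hessian of the restriction is the restriction of the Hessian. This proves the claim.

**Step 2: Morse theory.** By Sard's theorem, almost every real number is a regular value of $f$. Let $0<s<t<k^{-k}$ be regular values, and put $N=f^{-1}([s,t])$.

The critical points of $f$ in $N$ form a compact subset of $f^{-1}((s,t))$. Choose a smooth function $\chi$ that equals $1$ near this subset and has compact support in $f^{-1}((s,t))$. For $a\in\mathbb R^W$ put
$$
g(z)=f(z)+\chi(z)\sum_ia_iz_i .
$$
For all sufficiently small $a$, the functions $f$ and $g$ have the same sublevel sets at $s$ and at $t$. Moreover, all critical points of $g$ in $N$ lie in the interior of $\{\chi=1\}$. By Sard's theorem, they are nondegenerate for almost every such $a$.

If $a$ is small enough, they also all have index at least $k$. Otherwise, along a sequence $a\to0$, critical points of index less than $k$ would converge to a critical point of $f$ in $N$. Their Hessians would converge in a local chart. This contradicts Step 1, because having at least $k$ negative eigenvalues is an open condition.

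Applying (T1) to $g$ gives
$$
H_j(\{f\le t\},\{f\le s\})=0\qquad(j\le k-1=d).
$$
The continuous maps $w\mapsto(\sqrt{w_i})_i$ and $z\mapsto(z_i^2)_i$ exhibit $(X_t,X_s)$ as a retract of this pair. Hence $H_j(X_t,X_s)=0$ for $j\le d$.

**Step 3: replacing $s$ by $0$.** By (T2), $X_0$ has an open neighbourhood $U$ in $X_t$ that deformation retracts onto it. By compactness, $X_s\subseteq U$ for every sufficiently small $s>0$. Choose such an $s<t$ that is a regular value of $f$. For $j\le d$, the isomorphism
$$
H_j(X_t,X_0)\longrightarrow H_j(X_t,U)
$$
factors through $H_j(X_t,X_s)=0$. This proves the proposition when $X$ is a simplex.

**Step 4: general complexes.** We use induction on the number of faces, the empty complex being trivial. If $X$ is not a simplex, write $X=X'\cup X''$ with $X'$ and $X''$ proper subcomplexes, and put $L=X'\cap X''$. On each of these subcomplexes, $F$ restricts to a cocycle whose polynomial is the restriction of $P_F$.

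By (T2), all the sublevel sets involved are subcomplexes of one triangulation. So we have the exact relative Mayer–Vietoris sequence
$$
H_j(X'_t,X'_0)\oplus H_j(X''_t,X''_0)\longrightarrow H_j(X_t,X_0)\longrightarrow H_{j-1}(L_t,L_0).
$$
By induction, the outer terms vanish for $j\le d$ and almost every $t\in(0,k^{-k})$. Hence so does the middle term. $\square$

## 4. Proof of the selection theorem

### Proof of Theorem 1

Put
$$
D(x)=\Pr\big[x\in T(\Delta_{\{v_0,\dots,v_d\}})\big].
$$
Suppose that $D(x)<\gamma_d=k!\,k^{-k}$ for every $x\in M$. Since $D$ takes finitely many values, $\max D=k!\,t_0$ for some $t_0<k^{-k}$.

We will construct a single complex with a single cocycle, on which moving the point $x$ corresponds to changing the vertex weights.

**Step 1: a fine triangulation.** Let $C=T(\Delta_V)$. For $x\in M$, let $O_x$ be the complement of the union of those sets $T(\Delta_S)$, $S\subseteq V$, that do not contain $x$. Then $O_x$ is an open neighbourhood of $x$, and
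$$
T(\Delta_S)\cap O_x\ne\emptyset\quad\Longrightarrow\quad x\in T(\Delta_S). \tag{4}
$$

Triangulate $M$. Only finitely many closed simplices meet the compact set $C$. After sufficiently many barycentric subdivisions, every simplex meeting $C$ is contained in some $O_x$, by the Lebesgue number lemma.

Let $B$ be the finite subcomplex formed by the $d$-simplices that meet $C$, together with their faces. Let $B'\subseteq B$ consist of the simplices disjoint from $C$; it may be empty.

Every $(d-1)$-simplex meeting $C$ lies in exactly two $d$-simplices, and both belong to $B$. So the sum of the $d$-simplices of $B$ defines a class $[B]\in H_d(B,B')$. For $p\in C$, this sum includes every $d$-simplex containing $p$. Hence $[B]$ maps to the generator of $H_d(M,M\setminus\{p\})$.

**Step 2: the space of weights.** Let $Y$ be the vertex set of $B$. Using barycentric coordinates, we regard each point of $B$ as a probability vector on $Y$. Put $W=V\times Y$ and
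$$
X=\bigcup_{\rho}\Delta_{V\times\operatorname{vert}(\rho)}\subseteq\Delta_W,
$$
where $\rho$ ranges over the simplices of $B$.

A point $w\in X$ has marginals $w_V\in\Delta_V$ and $w_Y\in B$. Define continuous maps
$$
G\colon X\to M\times M,\quad G(w)=(T(w_V),\,w_Y),
\qquad\qquad
\iota\colon B\to X,\quad \iota(b)=\mu\otimes b .
$$
Let $K\subseteq X$ be the subcomplex of closed faces whose $G$-image misses the diagonal.

If $\rho$ is a simplex of $B'$, then $G(\Delta_{V\times\operatorname{vert}(\rho)})\subseteq C\times\rho$ misses the diagonal. Thus $\iota(B')\subseteq K$.

**Step 3: the cocycle.** Let $u$ be the class from (T3), and consider $G^*u\in H^d(X,K)$. We have $G(\iota(b))=(p,b)$ with the fixed point $p=T(\mu)\in C$. Step 1 and (T3) therefore give
$$
\langle G^*u,\ \iota_*[B]\rangle=1. \tag{5}
$$

Represent $G^*u$ by a relative simplicial cocycle $F$. Thus $F$ is a $d$-cocycle on $X$, and none of its members is a face of $K$. Define the sets $X_t$ using this $F$.

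Then $K\subseteq X_0$, and $F$ vanishes on the subcomplex $X_0$. So $F$ defines a class in $H^d(X,X_0)$ that maps to $G^*u\in H^d(X,K)$. By (5),
$$
\iota_*[B]\ne0\quad\text{in }H_d(X,X_0). \tag{6}
$$

**Step 4: the image of $\iota$ lies in $X_{t_0}$.** Let $b\in B$. Choose a $d$-simplex $\rho$ of $B$ containing $b$, and a point $x$ with $\rho\subseteq O_x$.

Draw $(v_0,y_0),\dots,(v_d,y_d)$ independently from $\mu\otimes b$. The $v_i$ are independent samples from $\mu$, and the $y_i$ are vertices of $\rho$. With probability $k!\,P_F(\iota(b))$, these $k$ pairs form a member $\sigma$ of $F$.

When this happens, $\Delta_\sigma$ is not a face of $K$. So some $w\in\Delta_\sigma$ satisfies $T(w_V)=w_Y$. Here $w_V\in\Delta_{\{v_0,\dots,v_d\}}$ and $w_Y\in\rho\subseteq O_x$. By (4), we get $x\in T(\Delta_{\{v_0,\dots,v_d\}})$. Consequently,
$$
k!\,P_F(\iota(b))\le D(x)\le k!\,t_0 .
$$

**Step 5: the contradiction.** By Proposition 5, there is a $t\in(t_0,k^{-k})$ with $H_d(X_t,X_0)=0$. By Step 4, the map $\iota\colon(B,B')\to(X,X_0)$ factors through $(X_t,X_0)$. Hence $\iota_*[B]=0$ in $H_d(X,X_0)$, contradicting (6). $\square$

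### Proof of Corollary 2

(a) Take $\mu$ uniform, and let $x$ be given by Theorem 1. Enlarge $\{v_0,\dots,v_d\}$ to a $k$-element set by adding uniformly random new vertices if necessary. By symmetry, the resulting set is uniformly distributed on $\binom Vk$. The image of its face contains $T(\Delta_{\{v_0,\dots,v_d\}})$, so it contains $x$ with probability at least $\gamma_d$.

(b) Part (a) and (1) give $\gamma_d\le c_d^{\rm top}\le c_d\le\gamma_d$.

(c) Let $\nu$ be the measure, and choose finitely supported probability measures $\nu_m$ converging weakly to $\nu$. Theorem 1, applied to affine maps, gives a point $x_m$ with the required property for $\nu_m$.

By tightness, there is a closed ball whose complement has $\nu_m$-measure less than $\gamma_d/k$ for every $m$. All the $x_m$ lie in this ball, so we may assume $x_m\to x$. Then $\delta_{x_m}\otimes\nu_m^{\otimes k}$ converges weakly to $\delta_x\otimes\nu^{\otimes k}$, where $\delta_x$ denotes the point mass at $x$. The set
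$$
\{(y,p_0,\dots,p_d):y\in\operatorname{conv}(p_0,\dots,p_d)\}
$$
is closed. By the portmanteau theorem, it has measure at least $\gamma_d$ under the limit measure. $\square$

## 5. The cofilling profile

This section is independent of Sections 2–4. Let $|V|=n$. For $E\subseteq\binom Vj$, put $\|E\|=|E|/\binom nj$. The coboundary $\delta E$ consists of the $(j+1)$-sets that contain an odd number of members of $E$. The family $E$ is *minimal* if no smaller family has the same coboundary. Following [MW], define
$$
\varphi_d(\alpha)=\liminf_{n\to\infty}\ \min\Big\{\|\delta E\|:E\subseteq\tbinom Vd\text{ minimal},\ \|E\|\ge\alpha\Big\}.
$$

For a cocycle $F\subseteq\binom Vk$, let $m(F)$ be the least size of a family $E$ with $\delta E=F$. For $a\in V$, let
$$
F^a=\{\sigma\setminus\{a\}:a\in\sigma\in F\}.
$$
Then $\delta F^a=F$. This is immediate on $k$-sets containing $a$. On any other $k$-set $\tau$, it is the cocycle condition for $\tau\cup\{a\}$. Averaging over $a$ gives the basic bound of Gromov and of Linial, Meshulam and Wallach (see [MW, Lemma 3]):
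$$
m(F)\le\tfrac kn|F|. \tag{7}
$$

To improve (7), we mark some vertices in each edge so that adjacent edges usually receive the same marks. As in [MW], vertices of high degree are treated separately. For the other edges we choose a subset of maximal weighted degree, a device familiar from spreadness arguments such as [ALWZ].

### Proof of Theorem 3

Let $E\subseteq\binom Vd$ be minimal, and put $F=\delta E$ and $\beta=\|F\|$. Then $|E|=m(F)$.

**Step 1: a bound from any marking.** Suppose each $\sigma\in F$ is assigned a subset $S(\sigma)\subseteq\sigma$. Every $(k+1)$-set contains an even number of edges of $F$; split these edges into pairs arbitrarily. Call such a pair $\{\sigma,\sigma'\}$ *bad* if $S(\sigma)\ne S(\sigma')$. Let $b$ be the total number of bad pairs.

For $a\in V$, let
$$
R_a=\{\sigma\setminus\{a\}:\sigma\in F,\ a\in S(\sigma)\}\subseteq F^a .
$$
We have $F=\delta(F^a\setminus R_a)+\delta R_a$. Applying (7) to the cocycle $\delta R_a$ gives
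$$
m(F)\le|F^a|-|R_a|+\tfrac kn|\delta R_a|. \tag{8}
$$

Exactly $|R_a|$ members of $\delta R_a$ contain $a$. If $\tau\in\delta R_a$ does not contain $a$, then $\tau\cup\{a\}$ contains an odd number of edges $\sigma$ with $a\in S(\sigma)$, so it contains a bad pair. Each $(k+1)$-set arises as $\tau\cup\{a\}$ in $k+1$ ways. Therefore
$$
\sum_a|\delta R_a|\le k|F|+(k+1)b .
$$
Summing (8) over $a$ yields
$$
n\,m(F)\le k|F|-\sum_{\sigma\in F}|S(\sigma)|+\frac{k^2}n|F|+\frac{k(k+1)}n\,b. \tag{9}
$$

**Step 2: the marking.** Put $\varepsilon=1/(2^kk^2(k+1))$. For nonempty $\tau\subseteq V$, let $\deg\tau$ be the number of edges containing $\tau$. Call $(\varepsilon n)^{|\tau|}\deg\tau$ the *score* of $\tau$. Let
$$
H=\{a\in V:\deg\{a\}\ge(\varepsilon n)^{k-1}\}.
$$
Then
$$
|H|\le\frac{k|F|}{(\varepsilon n)^{k-1}}\le\varepsilon^{1-k}\beta n .
$$

Let $F_0$ be the set of edges disjoint from $H$. For $\sigma\in F\setminus F_0$, put $S(\sigma)=\sigma\cap H$. For $\sigma\in F_0$, let $S(\sigma)$ be the nonempty subset of $\sigma$ with the largest score. Ties are broken by one fixed linear order on the subsets of $V$.

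An edge $\sigma\in F_0$ has score $(\varepsilon n)^k$, while each of its singletons has a smaller score. So $|S(\sigma)|\ge2$ for $\sigma\in F_0$, and
$$
\sum_{\sigma\in F}|S(\sigma)|\ge|F|+|F_0|. \tag{10}
$$

**Step 3: counting bad pairs.** Write a pair as $\sigma=\rho\cup\{v\}$, $\sigma'=\rho\cup\{c\}$, where $\rho=\sigma\cap\sigma'$. The pair is determined by $(\sigma,c)$, because $\sigma'$ is the partner of $\sigma$ in $\sigma\cup\{c\}$. Likewise it is determined by $(\sigma',v)$. So at most $|F||H|$ pairs have $v\in H$ or $c\in H$.

Consider any other bad pair. Then $\sigma\cap H=\sigma'\cap H$, so both edges lie in $F_0$. If $S(\sigma)$ and $S(\sigma')$ were both contained in $\rho$, each would be the best nonempty subset of $\rho$, and they would be equal. So, after interchanging the two edges if necessary, $c\in S(\sigma')$.

Now $\tau=S(\sigma')\setminus\{c\}$ is a nonempty subset of $\rho$. Comparing its score with that of $S(\sigma')$ gives
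$$
\deg(\tau\cup\{c\})\ge\frac{\deg\tau}{\varepsilon n}.
$$
We have $\deg\tau>0$ and $\sum_{c\notin\tau}\deg(\tau\cup\{c\})\le k\deg\tau$. So for a given $\tau$, at most $k\varepsilon n$ vertices $c$ satisfy this inequality. Each $\sigma\in F_0$ has at most $2^k$ subsets $\tau$. Hence
$$
b\le|F||H|+2^kk\varepsilon n|F_0|=|F||H|+\frac n{k(k+1)}|F_0|. \tag{11}
$$

**Step 4: conclusion.** Substitute (10) and (11) into (9). The terms in $|F_0|$ cancel, leaving
$$
n|E|\le|F|\Big(k-1+\frac{k^2}n+k(k+1)\varepsilon^{1-k}\beta\Big).
$$
Put $\Lambda=(k+1)\varepsilon^{1-k}$. Since $|F|\le\beta\,\frac nk\binom n{k-1}$, we obtain
$$
\|E\|\le\Big(\frac d{d+1}+\frac kn\Big)\beta+\Lambda\beta^2 .
$$

If $\varphi_d(\alpha)\ge2\alpha$, the theorem is immediate. Otherwise, letting $n\to\infty$ along a sequence that realizes the lower limit gives
$$
\alpha\le\tfrac d{d+1}\,\varphi_d(\alpha)+4\Lambda\alpha^2 .
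$$
So the theorem holds with $C_d=8\Lambda$. $\square$

## References

Numbered statements in [BK], [BMN] and [MW] refer to the arXiv versions.

[ALWZ] R. Alweiss, S. Lovett, K. Wu, J. Zhang, Improved bounds for the sunflower lemma, *Ann. of Math.* 194 (2021).

[B] I. Bárány, A generalization of Carathéodory's theorem, *Discrete Math.* 40 (1982).

[BK] I. Bárány, G. Kalai, Helly-type problems, arXiv:2108.08804.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

[BF] E. Boros, Z. Füredi, The number of triangles covering the center of an $n$-set, *Geom. Dedicata* 17 (1984).

[BMN] B. Bukh, J. Matoušek, G. Nivasch, Stabbing simplices by points and flats, *Discrete Comput. Geom.* 43 (2010); arXiv:0804.4464.

[G] M. Gromov, Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry, *Geom. Funct. Anal.* 20 (2010).

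[J] Z. Jiang, A slight improvement to the colored Bárány's theorem, arXiv:1405.2503.

[K] R. Karasev, A simpler proof of the Boros–Füredi–Bárány–Pach–Gromov theorem, *Discrete Comput. Geom.* 47 (2012); arXiv:1012.5890.

[KMS] D. Král', L. Mach, J.-S. Sereni, A new lower bound based on Gromov's method of selecting heavily covered points, *Discrete Comput. Geom.* 48 (2012); arXiv:1108.0297.

[M] J. Milnor, *Morse Theory*, Princeton University Press, 1963.

[MS] T. Motzkin, E. Straus, Maxima for graphs and a new proof of a theorem of Turán, *Canad. J. Math.* 17 (1965).

[MW] J. Matoušek, U. Wagner, On Gromov's method of selecting heavily covered points, arXiv:1102.3515.

[Si] J. Simons, Minimal varieties in Riemannian manifolds, *Ann. of Math.* 88 (1968).

[Sp] E. Spanier, *Algebraic Topology*, McGraw-Hill, 1966.

[W] U. Wagner, *On $k$-Sets and Applications*, PhD thesis, ETH Zürich, 2003.
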